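# The Markoff graph modulo p is connected for every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Baragar and of Bourgain, Gamburd and Sarnak that the Markoff graph modulo $p$ is connected for every prime $p$. The proof uses the stable reduction of $\mathrm{PSL}_2(\mathbb F_p)$-covers of elliptic curves and the irreducibility of a Lamé spectral curve in characteristic $p$. We also sharpen the bound of Konyagin, Shparlinski and Vyugin for polynomial equations in cosets of multiplicative subgroups.

## 1. Introduction

Konyagin, Shparlinski and Vyugin [KSV] prove two theorems, one on the Markoff equation and one on polynomial equations in subgroups. We improve both.

### The Markoff equation

Let $\mathcal M_p$ be the set of nonzero solutions in $\mathbb F_p^3$ of
$$x_1^2+x_2^2+x_3^2=3x_1x_2x_3 .$$
Let $\Gamma$ be the group generated by the coordinate permutations and the Vieta involutions $R_i:x_i\mapsto 3x_jx_k-x_i$. Let $\mathcal C_p$ be the largest $\Gamma$-orbit in $\mathcal M_p$. Baragar [Ba] and Bourgain, Gamburd and Sarnak [BGS] conjectured that $\mathcal C_p=\mathcal M_p$ for every prime. This is Conjecture 1.1 of [KSV]. The following was known.

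* By [BGS], $\#(\mathcal M_p\setminus\mathcal C_p)\le p^{o(1)}$. This was improved to $\exp((\log p)^{2/3+o(1)})$ in [KMSV], and conditionally to $(\log p)^B$ in [KSV, Theorem 1.6].
* Chen [Ch1] proved that, for $p>3$, every orbit has size divisible by $p$. This gives the conjecture for large $p$. Martin [Ma1] found a short proof of the divisibility.
* The conjecture holds for $p>3.45\cdot10^{392}$ (Eddy, Fuchs, Litman, Martin and Tripeny [EFLMT]), for $p<10^6$ (Brown [Br]), and whenever $24504480\nmid p^2-1$ (Martin [Ma2]).

We settle the conjecture, without computer calculation.

**Theorem 1.** *For every prime $p$ we have $\mathcal C_p=\mathcal M_p$. Every element of $\mathcal M_p$ is obtained from $(1,1,1)$ by Vieta involutions, and hence is the reduction of a solution in positive integers.*

For $p\ge5$ one has $\#\mathcal M_p=4pd$, where $d=\frac14\big(p+3\big(\frac{-1}{p}\big)\big)$. The new point is that every orbit has size divisible by $d$.

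Up to signs, a Markoff triple modulo $p$ corresponds to a $\mathrm{PSL}_2(\mathbb F_p)$-cover of the generic elliptic curve. We show that the stable reduction of this cover determines an eigenvalue of a $d\times d$ Lamé operator (§§3–4). The characteristic polynomial of that operator is irreducible (§2), so Galois theory gives the divisibility (§5).

The dictionary with covers is from [Ch1]. Chen [Ch2] has also used stable reduction, to obtain the lower bound $p$ for orbits on generalized Markoff surfaces. Links between reductions of covers and second-order differential equations appear in [Mo, BW]. Our main external tool is the stable reduction theory of Raynaud, Henrio and Wewers, which we state in §4.

### Polynomial equations in subgroups

**Theorem 2.** *Let $P\in\overline{\mathbb F}_p[X,Y]$ be irreducible of bidegree $(m,n)$, with at least three monomials. Let $\mathcal G\subset\overline{\mathbb F}_p^{\,*}$ be a subgroup of order $t$, where $100m^2n^2\le t\le p/(10mn)$. Then the number of zeros of $P$ in the union of any $h$ cosets of $\mathcal G^2$ is at most*
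$$7.2\,(mnht)^{2/3}+mnh\,(3+5t^2/p).$$

Theorem 1.2 of [KSV] gives the bound $12mn(m+n)g\,(ht)^{2/3}$, where $g\ge1$ is an invariant of the non-homogeneous polynomial $P$. It assumes that the lowest homogeneous part of $P$ has at least two monomials, and that
$$\max\{h^2,c_0(m,n)\}\le t\le\tfrac12p^{3/4}h^{-1/4}.$$
In this range, with $c_0=100m^3n^3$, Theorem 2 applies. Moreover $3h\le0.3(ht)^{2/3}$ and $5ht^2/p\le2(ht)^{2/3}$, so our bound is less than $10mn(ht)^{2/3}$.

Thus we remove the factor $(m+n)g$, the condition $t\ge h^2$, and the condition on the lowest homogeneous part. We do not improve the exponent $2/3$. For $h=1$, a bound of this shape is due to Corvaja and Zannier [CZ]. Theorem 2 is proved in §6, independently of the rest.

### Notation for §§2–5

Let $p\ge5$, $G=\mathrm{PSL}_2(\mathbb F_p)$ and $\ell=(p-1)/2$. Write $\ell=2s+3\varepsilon$ with $\varepsilon\in\{0,1\}$ and $s\ge0$. Then $d=s+1$. Put $\rho=\varepsilon+\frac12\in\mathbb F_p$, so that
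$$2s-2+3\rho=-1\quad\text{in }\mathbb F_p. \tag{1}$$
The letter $k$ denotes an algebraically closed field of characteristic $p$.

## 2. The Lamé curve modulo p

Let $f=x(x-\lambda)(x-\mu)$ and
$$Tu=fu''+\rho f'u'+s^2xu .$$
By (1),
$$Tx^j=(s-j)^2x^{j+1}-(\lambda+\mu)\,j(j+2\varepsilon)\,x^j+\lambda\mu\, j(j-1+\rho)\,x^{j-1}. \tag{2}$$
So $T$ acts by a tridiagonal matrix on the $d$-dimensional space of polynomials of degree at most $s$. Its characteristic polynomial $F(\beta,\lambda,\mu)=\det(\beta-T)$ is homogeneous of degree $d$ and monic in $\beta$.

**Proposition 3.** *The projective plane curve $F=0$ over $\overline{\mathbb F}_p$ is nonsingular. Consequently $F(\beta,\lambda,1)$ is irreducible and separable over $\overline{\mathbb F}_p(\lambda)$.*

For the analogous curves over $\mathbb C$, see [EGMP]. We use Stieltjes' equations for the zeros of an eigenpolynomial.

*Proof.* Any two components of a projective plane curve meet, so a nonsingular one is irreducible. The second assertion therefore follows from the first, Gauss's lemma and $d<p$.

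For the first assertion we may assume $s\ge1$. At a point of the curve we have $(\lambda,\mu)\neq(0,0)$.

If $\lambda\mu=0$, then $T$ is triangular, with eigenvalues $-(\lambda+\mu)j(j+2\varepsilon)$ for $0\le j\le s$. These are distinct because $2s+2\varepsilon<p$. Hence $\partial F/\partial\beta\ne0$. If $\lambda=\mu$, the translation $x\mapsto x+\lambda$ reduces to this case, up to adding a scalar to $T$.

Now suppose that $(\beta_0,\lambda_0,1)$ is a singular point with $\lambda_0\ne0,1$. Let $R=\overline{\mathbb F}_p[\eta_1,\eta_2]/(\eta_1,\eta_2)^2$ and put
$$\beta=\beta_0+\eta_1,\qquad\lambda=\lambda_0+\eta_2,\qquad \mu=1 .$$
Then $F(\beta,\lambda,1)=0$ in $R$.

The entries $(s-j)^2$ with $j<s$ are units. So we can solve successively for the coefficients of a monic $u\in R[x]$ of degree $s$ such that $(T-\beta)u$ is constant. Computing the determinant with the basis $1,x,\dots,x^{s-1},u$ in the source shows that this constant is a unit multiple of $F(\beta,\lambda,1)$. Hence $Tu=\beta u$.

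Work modulo $(\eta_1,\eta_2)$ for a moment, and let $a$ be a root of $u$ of multiplicity $j$, so $1\le j\le s$. If $f(a)=0$, the lowest-order term of $Tu=\beta u$ at $a$ gives $j(j-1+\rho)=0$. This is impossible since $0<2j-1+2\varepsilon<p$. So $f(a)\ne0$, and the lowest-order term gives $j(j-1)=0$, that is, $j=1$.

The roots therefore lift to $R$:
$$u=\prod_{i=1}^s(x-x_i),\qquad x_i=a_i+v_i\eta_1+w_i\eta_2,$$
where the $a_i$ are distinct and different from $0,1,\lambda_0$. Evaluating $Tu=\beta u$ at $x_i$ gives
$$\mathcal B_i:=\sum_{j\ne i}\frac2{x_i-x_j}+\rho\Big(\frac1{x_i}+\frac1{x_i-1}+\frac1{x_i-\lambda}\Big)=0. \tag{3}$$
Comparing coefficients of $x^s$ gives $\beta=-\sum x_i-(\lambda+1)s(s+2\varepsilon)$. Hence
$$\sum v_i=-1. \tag{4}$$

Regard the $\mathcal B_i$ as rational functions of $x_1,\dots,x_s,\lambda$. Let $H=(\partial\mathcal B_i/\partial x_j)$ and $b=(\partial\mathcal B_i/\partial\lambda)$, evaluated at $(a_1,\dots,a_s,\lambda_0)$. The matrix $H$ is symmetric. By (3), $Hv=0$ and $Hw+b=0$. Therefore
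$$v^{\mathsf T}H=0,\qquad v^{\mathsf T}b=0. \tag{5}$$

Consider the derivation
$$\mathcal V=\sum_j (x_j^2-x_j)\frac{\partial}{\partial x_j}+(\lambda^2-\lambda)\frac\partial{\partial\lambda}.$$
If $c$ is $0$, $1$, $\lambda$ or $x_j$ with $j\neq i$, then
$$\mathcal V\frac1{x_i-c}=1-\frac{2x_i-1}{x_i-c}.$$
Thus $\mathcal V\mathcal B_i=2(s-1)+3\rho-(2x_i-1)\mathcal B_i$. By (1) and (3),
$$H\,(a_j^2-a_j)_j+(\lambda_0^2-\lambda_0)\,b=-(1,\dots,1)^{\mathsf T}.$$
Multiplying by $v^{\mathsf T}$ and using (5) gives $\sum v_i=0$. This contradicts (4). ∎

## 3. Covers of the affine line

Suppose that an inertia group of a Galois cover of curves over $k$ has order $pe$, with $p\nmid e$. Let $j$ be its positive ramification break in the lower numbering. The *conductor* is $\sigma=j/e$, the break in the upper numbering.

**Lemma 4.** *Consider a connected $G$-Galois cover of $\mathbb P^1_k$, unramified outside $\infty$, with conductor $\sigma$ at $\infty$. If $\sigma\le2$, then $\sigma=\frac{p+1}{p-1}=1+\frac1\ell$.*

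*Proof.* Since $H^2(\pi_1(\mathbb A^1_k),\{\pm1\})=0$, the monodromy lifts to $\tilde G=\mathrm{SL}_2(\mathbb F_p)$. The lift is surjective, because $\tilde G\to G$ does not split. It has the same conductor, because the upper numbering is compatible with quotients.

Let $A$ be the resulting étale $\tilde G$-extension of $k[t]$, and set
$$M=\{(a_1,a_2)\in A^2:\ (ga_1,ga_2)=(a_1,a_2)\,g\ \text{ for all }g\in\tilde G\}.$$
By Galois descent, $M$ is a free $k[t]$-module of rank 2 and $A\otimes M=A^2$. The determinant of a basis of $M$ is an invariant unit of $A$, so it lies in $k^*$.

Let $L$ be the completion of $\operatorname{Frac}A$ at a place above $\infty$, and let $K_\infty=k((1/t))$. Write $\deg$ for minus the valuation, normalized by $\deg t=1$. Choose the place so that
$$\mathrm{Gal}(L/K_\infty)=\langle\tau\rangle\rtimes\Theta,\qquad \tau=\begin{pmatrix}1&1\\0&1\end{pmatrix},$$
where $\Theta$ consists of diagonal matrices $\gamma=\mathrm{diag}(\chi(\gamma),\chi(\gamma)^{-1})$. Put $L_1=L^{\langle\tau\rangle}$. Since $|\Theta|$ divides $p-1$, we have $\deg L_1^*\subset\frac1{p-1}\mathbb Z$.

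By Artin–Schreier theory, the least degree of an element $z\in L$ with $\tau z=z+1$ is $\sigma/p$. If $z$ is such an element of least degree, so is each $\chi(\gamma)^2\gamma z$. Averaging over $\Theta$, we may assume
$$\tau z=z+1,\qquad\gamma z=\chi(\gamma)^{-2}z,\qquad\deg z=\sigma/p .$$
Choose also $\pi\in L_1^*$ with $\gamma\pi=\chi(\gamma)\pi$ for all $\gamma\in\Theta$. After multiplying by a power of $t$, we may assume $-1\le\deg\pi<0$.

For $a\in M$ put $a_3=a_2-za_1$. Then $a_1/\pi$ and $\pi a_3$ are fixed by $\tau$ and $\Theta$, so they lie in $K_\infty$. On a basis of $M$, the linear map $a\mapsto(a_1/\pi,\pi a_3)$ has determinant in $k^*$. Hence the conditions
$$\deg(a_1/\pi)\le0,\qquad\deg(\pi a_3)\le-1$$
extend $M$ to a vector bundle of rank 2 and degree $-1$ on $\mathbb P^1$. By Riemann–Roch this bundle has a nonzero section. So there is a nonzero $a\in M$ with
$$\deg a_1<0,\qquad\deg a_3\le0 .$$

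Since $\tilde G$ acts irreducibly on $\mathbb F_p^2$, the elements $a_1,a_2$ are linearly independent over $\mathbb F_p$. Hence Dickson's invariant
$$N=a_1a_2^p-a_1^pa_2=a_1\prod_{c\in\mathbb F_p}(a_2+ca_1)$$
is a nonzero element of $A^{\tilde G}=k[t]$.

As $\deg N\ge0$ and $\deg a_1<0$, we must have $\deg a_2>0$. Since $\deg a_3\le 0$, it follows that $\deg a_2=\deg a_1+\sigma/p$. Therefore
$$\deg N=\deg a_1+p\deg a_2=(p+1)\deg a_1+\sigma .$$
Write $\deg a_1=-b/(p-1)$, where $b\ge1$ is an integer. Then
$$\sigma=\deg N+b\,\frac{p+1}{p-1}.$$
If $\sigma\le2$, this forces $b=1$ and $\deg N=0$. ∎

## 4. Stable reduction

Let $K_0$ be a complete discretely valued field of characteristic 0 with residue field $k$. Let $E/K_0$ be an elliptic curve with good reduction $\bar E$. Let $Y\to E$ be a connected $G$-Galois cover over $\overline{K_0}$, branched only at the origin $O$, with ramification index $p$.

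### 4.1. The known theory

Let $\bar Y$ be the stable reduction of $Y$, marked by its ramification points, and let $\bar X=\bar Y/G$. The cover has bad reduction, and $p$ divides $|G|$ exactly once. Hence the following facts apply. They are [We, §1.1, Lemma 1.4, §1.3.2, Propositions 1.7 and 1.8], based on work of Raynaud [Ra] and Henrio. See also [Ob, §§2–3].

**(S1)** The curve $\bar Y$ is connected. Each of its rational components contains at least three nodes or marked points, and its nodes lie over nodes of $\bar X$. The curve $\bar X$ is $\bar E$ with trees of projective lines attached. A *tail* is a component other than $\bar E$ that meets the rest of $\bar X$ in one point. All other components, including $\bar E$, are *interior*. The point $O$ specializes to a smooth point $o$ of $\bar X$ on an interior component.

For each component $W$ of $\bar X$, choose a component $Y_W$ of $\bar Y$ above it.

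**(S2)** If $W$ is a tail, then $Y_W\to W$ is a separable Galois cover, wildly ramified at the node and étale elsewhere. Denote its conductor by $\sigma_W$.

**(S3)** If $W$ is interior, the inertia group $I$ of $Y_W$ has order $p$. There is a factorization $Y_W\to Z_W\to W$. The first map is purely inseparable of degree $p$. The second is Galois with group $\mathrm{Stab}(Y_W)/I$, and is étale away from the nodes and $o$. The curve $Z_W$ carries a nonzero rational differential $\omega_W$. It is logarithmic or exact, and it is an eigenvector for this Galois group.

The group $N_G(I)/I$ has order $\ell$. So $\phi_W=\omega_W^{\otimes\ell}$ descends to $W$. For $P\in W$, let $P'\in Z_W$ lie above $P$ with ramification index $e$, and put
$$\sigma(W,P)=\frac{\operatorname{ord}_{P'}\omega_W+1}{e}=1+\frac{\operatorname{ord}_P\phi_W}{\ell}.$$

**(S4)** We have $\sigma(W,P)=1$ unless $P$ is a node or $P=o$. If $o\in W$, then $\sigma(W,o)=0$. If $W$ meets an interior component $W'$ at $P$, then $\sigma(W,P)+\sigma(W',P)=0$. If $W$ meets a tail $W'$ at $P$, then $\sigma(W,P)=\sigma_{W'}$. (The sign at a tail is the one in Raynaud's vanishing cycle formula, [We, §1.4].)

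**(S5)** If $o\in W$, then $\omega_W$ is logarithmic and is given as follows. Write the function field of $Y$ over the fixed field of $I$ as a Kummer extension generated by $q^{1/p}$, where $q$ is a unit for the valuation defined by $Y_W$. Then $\omega_W=d\bar q/\bar q$, up to a factor in $\mathbb F_p^*$.

### 4.2. The reduction of our covers

**Lemma 5.** *Let $W$ be interior. Let $\theta$ be a nonzero rational differential on $W$, define $\partial$ by $dg=(\partial g)\theta$, and write $\phi_W=h\theta^{\ell}$. Suppose that $h$ has a simple zero at a point $P$ where $\theta$ has no zero or pole. Then $(\partial^2h)(P)=0$.*

*Proof.* On $Z_W$ write $\omega_W=g\theta$. Then $g^\ell=h$, so $\omega_W=g^ph^{-2}\theta$. The Cartier operator gives
$$\mathcal C\omega_W=g\,\mathcal C(h^{-2}\theta).$$
Since $\mathcal C\omega_W$ is $\omega_W$ or $0$, the form $\mathcal C(h^{-2}\theta)$ is $\theta$ or $0$. It is regular at $P$, so $h^{-2}\theta$ has residue zero at $P$. Using $h$ as a local parameter, this residue is
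$$\operatorname{res}_P\frac{dh}{h^2\,\partial h}=-\frac{\partial^2h}{(\partial h)^3}(P).\qquad∎$$

The next result is an analogue of Wewers' structure theorem for three-point covers [We, Theorem 2].

**Proposition 6.** *The only interior component is $\bar E$. Moreover*
$$\operatorname{div}\phi_{\bar E}=P_1+\dots+P_\ell-\ell\,O,$$
*where the points $P_i$ are distinct and different from $O$.*

*Proof.* **Step 1: the vanishing cycle formula.** For an interior component $W$ of genus $g_W$ we have $\sum_P(\sigma(W,P)-1)=2g_W-2$. Sum this over the interior components, say $c$ in number.

The right side totals $-2(c-1)$. On the left, each of the $c-1$ nodes between interior components contributes $-2$, and $o$ contributes $-1$. Hence
$$\sum_{W\text{ a tail}}(\sigma_W-1)=1. \tag{6}$$

**Step 2: the tails.** Let $W$ be a tail, and let $G_W$ be the Galois group of $Y_W\to W$. The affine line has no nontrivial connected étale Galois cover of degree prime to $p$. So $G_W$ is generated by elements of order $p$. Any two distinct subgroups of order $p$ generate $G$. Hence $|G_W|=p$ or $G_W=G$.

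If $G_W=G$, then $\sigma_W>1$ by Lemma 4. If $|G_W|=p$, then $\sigma_W$ is a positive integer. It is not 1, since otherwise $Y_W$ would be rational with one node and no marked point. By (6), every tail therefore has $1<\sigma_W\le2$.

Suppose that some tail has $|G_W|=p$. Then $\sigma_W=2$, so by (6) it is the only tail. Attach a subgroup of order $p$ to each component of $\bar Y$: its stabilizer if it lies over the tail, and its inertia group otherwise.

At any node of $\bar Y$, one of the two components lies over an interior component. Call its inertia group $I$. The stabilizer of the node stabilizes that component, so it lies in $N_G(I)$. The only subgroup of order $p$ in $N_G(I)$ is $I$. Both attached subgroups fix the node, so both equal $I$.

Since $\bar Y$ is connected, the same subgroup is attached to every component. It is then normal in the simple group $G$, a contradiction.

Hence $G_W=G$ for every tail. Lemma 4 gives $\sigma_W=1+1/\ell$, and by (6) there are exactly $\ell$ tails. By (S4), the form $\phi$ on an interior component has a simple zero wherever a tail is attached.

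**Step 3: no other interior components.** Suppose that there is an interior component $W\ne\bar E$, and take one farthest from $\bar E$. It meets exactly one other interior component, say at $t=\infty$ for a coordinate $t$ on $W$. It also meets $a$ tails, where $1\le a\le\ell$.

If $o\in W$, the identity $\sum_P(\sigma(W,P)-1)=-2$ gives $\sigma(W,\infty)=-a/\ell<0$. Then $\omega_W$ has a pole of order at least 2. This is impossible, because $\omega_W$ is logarithmic by (S5).

If $o\notin W$, then $\phi_W=h(t)\,dt^{\ell}$, where $h$ is a squarefree polynomial of degree $a$. Lemma 5 gives $h\mid h''$, so $h''=0$. As $a<p$, this forces $a=1$. The tame cover $Z_W\to W$ is then branched at most at the two nodes. So $Z_W$ is rational, with one point above each node. Hence $Y_W$ is rational with two nodes and no marked point, contradicting (S1).

So $\bar E$ is the only interior component, $o$ is its origin, and (S4) gives the divisor. ∎

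**Corollary 7.** *Suppose that $\bar E$ is $y^2=f(x)=x(x-1)(x-\bar\lambda)$. Then*
$$\phi_{\bar E}=y^\varepsilon u(x)\,(dx/2y)^{\ell},$$
*where $u$ is a polynomial of degree $s$ satisfying $Tu=\beta u$ for some $\beta\in k$. In particular $F(\beta,\bar\lambda,1)=0$.*

*Proof.* Take $\theta=dx/2y$, so that $\partial x=2y$ and $\partial y=f'$. Write $\phi_{\bar E}=h\theta^\ell$. By Proposition 6 and Lemma 5, the function $Q=\partial^2h/h$ is regular away from $O$. It has at most a double pole at $O$, so $Q\in k+kx$.

Suppose that a nonzero function $g$, with a pole of order $i\ge0$ at $O$, satisfies $\partial^2g=Qg$. Comparing leading terms shows that the coefficient of $x$ in $Q$ is $i(i+1)$. These values are distinct modulo $p$ for $0\le i\le\ell$.

The even and odd parts of $h$ under $y\mapsto-y$ both satisfy $\partial^2g=Qg$. If both were nonzero, they would have distinct pole orders at most $\ell$, which is impossible. So one of them vanishes. Since $h$ has a pole of order $\ell=2s+3\varepsilon$, we get $h=y^\varepsilon u(x)$ with $\deg u=s$.

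Direct differentiation gives
$$Q=\frac{4(fu''+\rho f'u')}{u}+2\varepsilon f'' .$$
So $u$ divides $Tu$. By (2), $\deg Tu\le s$, so the quotient is a constant. ∎

The eigenvalue $\beta$ depends only on the divisor of $\phi_{\bar E}$. The components of $\bar Y$ above $\bar E$ are conjugate under $G$, so by (S5) this divisor depends only on the cover. We write $\beta=\beta(Y)$.

## 5. Proof of Theorem 1

For $p=2$, the set $\mathcal M_p$ consists of $(1,1,1)$ and its three Vieta neighbours. For $p=3$, it consists of the eight points $(\pm1,\pm1,\pm1)$, and $R_i$ changes the sign of $x_i$. So assume $p\ge5$.

Multiplying coordinates by 3 identifies $\mathcal M_p$ with the set $X$ of nonzero solutions of
$$x_1^2+x_2^2+x_3^2=x_1x_2x_3,$$
and $R_i$ becomes $x_i\mapsto x_jx_k-x_i$. By Carlitz [Ca],
$$|X|=p^2+3\Big(\frac{-1}{p}\Big)p=4pd.$$

Let $V$ be the group of order 4 that changes an even number of signs. It commutes with the $R_i$, and $\Gamma$ and $V$ normalize each other's orbit decompositions in the sense used below: $\Gamma$ normalizes $V$, so $\Gamma$ acts on $X/V$. A point of $X$ has at most one zero coordinate, so $V$ acts freely. Thus $|X/V|=pd$.

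### 5.1. Divisibility by p

This is Chen's theorem [Ch1]. We recall Martin's proof [Ma1].

On $X$ put $w_i=x_i/(x_jx_k)$ if $x_jx_k\ne0$, and $w_i=1/2$ otherwise. Then
$$w_1+w_2+w_3=1,\qquad w_i+w_i\circ R_i=1 .$$
Summing over a $\Gamma$-stable set $S\subset X$ gives $|S|=\frac32|S|$ in $\mathbb F_p$. So $p$ divides $|S|$. Hence every $\Gamma$-orbit in $X/V$ has size divisible by $p$.

### 5.2. Triples and covers

We use the following classical facts ([Mac]; see [Ch1, Theorem 5.2.10]). For $A,B\in\mathrm{SL}_2(\mathbb F_p)$ with $(\operatorname{tr}A,\operatorname{tr}B,\operatorname{tr}AB)=(x_1,x_2,x_3)$, we have
$$\operatorname{tr}[A,B]=x_1^2+x_2^2+x_3^2-x_1x_2x_3-2 .$$
The pair is absolutely irreducible exactly when this number is not 2. Every triple for which it is not 2 arises from a pair, unique up to $\mathrm{GL}_2(\mathbb F_p)$-conjugacy.

For a triple in $X$, the commutator has trace $-2$. It is not $-1$, since that would make all three traces zero. So its image in $G$ has order $p$. An irreducible subgroup of order divisible by $p$ is all of $\mathrm{SL}_2(\mathbb F_p)$, so the pair generates $G$.

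Conversely, take a generating pair of $G$ whose commutator has order $p$. Its lifts are absolutely irreducible, so their commutator has trace $-2$. Their trace triple is nonzero, since a pair with zero triple has abelian image in $G$. Changing the lifts changes the triple by $V$.

Let $\Pi$ be the free group of rank 2. Since $\operatorname{Aut}G=\mathrm{PGL}_2(\mathbb F_p)$, we obtain a bijection between $X/V$ and
$$\mathcal H=\{N\lhd\Pi:\ \Pi/N\cong G,\ \text{the commutator of the generators has order }p\text{ in }\Pi/N\}.$$
The Nielsen moves sending $(A,B)$ to $(B,A)$, $(A^{-1},AB)$ and $(A^{-1},B)$ generate $\operatorname{Aut}\Pi$. On triples they induce the transpositions $(12)$, $(23)$ and the involution $R_3$. So $\Gamma$-orbits in $X/V$ correspond to $\operatorname{Out}\Pi$-orbits in $\mathcal H$.

Let $K=\overline{\mathbb Q}(\lambda)$, with $\lambda$ transcendental, and let $\Omega$ be an algebraic closure of $K$. Let $E$ be the curve $y^2=x(x-1)(x-\lambda)$. By the Riemann existence theorem, $\pi_1(E_\Omega\setminus O)\cong\hat\Pi$, and the commutator generates an inertia group at $O$. So $\mathcal H$ is the set of isomorphism classes of connected Galois covers of $E_\Omega$ that have group isomorphic to $G$ and are branched only at $O$, with index $p$.

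The group $\mathrm{Gal}(\Omega/K)$ acts on $\mathcal H$ through the fundamental group of the base $\mathbb P^1\setminus\{0,1,\infty\}$ of the Legendre family. The topological fundamental group is dense in that group. It acts by the monodromy of the family of punctured tori, that is, through $\operatorname{Out}\Pi$ (cf. [Ch1, Theorem 2.5.2]). Hence **every $\operatorname{Out}\Pi$-orbit in $\mathcal H$ is stable under $\mathrm{Gal}(\Omega/K)$.**

### 5.3. Divisibility by d

Let $k_0=\overline{\mathbb F}_p(\bar\lambda)$, with $\bar\lambda$ transcendental, and let $k$ be its algebraic closure. Let $K_0$ be the fraction field of the ring of Witt vectors of $k$. Embed $\Omega$ in $\overline{K_0}$, sending $\lambda$ to a lift of $\bar\lambda$ in $K_0$.

For the induced valuation, $K$ has residue field $k_0$ and $\Omega$ has residue field $k$. The decomposition group $D\subset\mathrm{Gal}(\Omega/K)$ surjects onto $\operatorname{Aut}(k/k_0)$. Write $\gamma\mapsto\bar\gamma$ for this map. By Proposition 3, $D$ acts transitively on the set $\mathcal R\subset k$ of the $d$ roots of $F(\beta,\bar\lambda,1)$.

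The curve $E$ has good reduction, so Corollary 7 defines a map
$$\beta:\mathcal H\to\mathcal R.$$
We check that it is $D$-equivariant. Since $\Omega$ is algebraically closed, the stable model of $Y\in\mathcal H$ is defined over the valuation ring of $\Omega$. So the recipe (S5) can be carried out in $\Omega(Y)$. It uses only an extension $w'$ of the Gauss valuation of $\Omega(E)$, the inertia group $I$ of $w'$, and a Kummer generator $q$.

An element $\gamma\in D$ acts on $\Omega(E)$, fixing $x$ and $y$. It preserves the Gauss valuation, and acts on the residue field $k(\bar E)$ through $\bar\gamma$. It extends to an isomorphism $\Omega(Y)\to\Omega({}^\gamma Y)$, which carries $(w',I,q)$ to a valid choice of data for ${}^\gamma Y$.

Hence $\bar\gamma$ carries the divisor of $\phi_{\bar E}$ for $Y$ to the corresponding divisor for ${}^\gamma Y$. Since $T$ has coefficients in $k_0$, we obtain
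$$\beta({}^\gamma Y)=\bar\gamma\,\beta(Y).$$

Every $\operatorname{Out}\Pi$-orbit in $\mathcal H$ is $D$-stable, and maps equivariantly to the transitive $D$-set $\mathcal R$. The $d$ fibres of this map have equal size. So every $\Gamma$-orbit in $X/V$ has size divisible by $d$.

### 5.4. Conclusion

Since $\gcd(p,d)=1$ and $|X/V|=pd$, the group $\Gamma$ is transitive on $X/V$.

Let $\Gamma_0=\langle R_1,R_2,R_3\rangle$, so that $\Gamma=\Gamma_0S_3$. The point $(3,3,3)$ is fixed by permutations. Hence its $\Gamma_0$-orbit $\mathcal O$ equals its $\Gamma$-orbit, and $\mathcal O$ surjects onto $X/V$. Since $V$ commutes with $\Gamma_0$, it permutes the $\Gamma_0$-orbits. It remains to show that $V$ preserves $\mathcal O$.

Choose $\xi\in\mathbb F_{p^2}^*$ of order 4 if $p\equiv1\pmod4$, and of order $p+1$ if $p\equiv3\pmod4$. In both cases $\xi$ and $-\xi$ have the same even order $r$. Put $a=\xi+\xi^{-1}\in\mathbb F_p$.

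There is a point of $X$ with first coordinate $a$. In the first case, take $(0,1,\xi)$. In the second case $a\ne0,\pm2$, and the nondegenerate form $x_2^2-ax_2x_3+x_3^2$ represents $-a^2$. So $\mathcal O$ contains a point $(x_1,x_2,x_3)$ with $x_1=\pm a$.

The element $(x_1,x_2,x_3)\mapsto(x_1,x_3,x_1x_3-x_2)$ of $\Gamma$ acts linearly on the last two coordinates. Its eigenvalues are $\xi^{\pm1}$ or $(-\xi)^{\pm1}$, so its $(r/2)$-th power is $-1$. Hence $(x_1,-x_2,-x_3)\in\mathcal O$.

This sign change maps $\mathcal O$ to a $\Gamma_0$-orbit meeting $\mathcal O$, so it preserves $\mathcal O$. Conjugating by permutations shows that all of $V$ preserves $\mathcal O$. Hence $\mathcal O=X$.

Finally, $(3,3,3)$ corresponds to $(1,1,1)\in\mathcal M_p$, and the Vieta involutions preserve the set of positive integer solutions. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

We use a variant of Stepanov's method in which the auxiliary polynomial vanishes identically on the curve. The notation is independent of §§2–5.

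**Setup.** Let $L=\overline{\mathbb F}_p(x,y)$ be the function field of $P=0$. Its genus is $\mathfrak g\le(m-1)(n-1)$. The functions $x$ and $y$ have degrees $n$ and $m$. If $S$ is the set of their zeros and poles, then $|S|\le2(m+n)$, so
$$2\mathfrak g-2+|S|\le2mn .$$
No function $x^ay^b$ with $(a,b)\neq(0,0)$ is constant, since otherwise $P$ would be a binomial.

Since $n<p$, the derivation $\delta=d/dx$ of $L$ is defined. Extend it to $L[U,V]$ by
$$\delta U=t\,\frac{\delta x}{x}\,U,\qquad\delta V=t\,\frac{\delta y}{y}\,V .$$
It commutes with the substitution $(U,V)=(x^t,y^t)$.

The cosets of $\mathcal G^2$ are the fibres of the $t$-th power map. For $q\in(\overline{\mathbb F}_p^{\,*})^2$, let $r(q)$ be the number of places of $L$ at which $(x^t,y^t)=q$. This bounds the number of zeros of $P$ in the corresponding coset. Label the given cosets so that $r(q_1)\ge\dots\ge r(q_h)$.

Fix $i\le h$ and put
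$$A_0=(32m^2n^2t^2/i)^{1/3},\qquad A=\big\lceil\max\{A_0,\,5mnt^2/p\}\big\rceil,\qquad H=A+\mathfrak g-1 .$$
The hypotheses give $A_0<0.7t$ and $5mnt^2/p\le t/2$. So $A\le t$ and $H<t$. Put $B_1=\lfloor2mt/A\rfloor$ and $B_2=\lfloor2nt/A\rfloor$.

**The auxiliary polynomial.** Take a divisor of degree $H$. Its Riemann–Roch space has dimension $A'\ge A$. The polynomials in $U,V$ of bidegree at most $(B_1,B_2)$ with coefficients in that space form a space of dimension $A'(B_1+1)(B_2+1)$.

Substituting $(x^t,y^t)$ maps them into a space of dimension at most $A'+t(nB_1+mB_2)$. Since
$$t(nB_1+mB_2)\le\tfrac A2\big(B_1(B_2+1)+B_2(B_1+1)\big)<A(B_1B_2+B_1+B_2),$$
this map has a nonzero kernel.

For a nonzero $\Phi\in L[U,V]$ and a place $v$, let $v(\Phi)$ be the least valuation of a coefficient. The height $-\sum_vv(\Phi)$ is nonnegative, and it is additive by Gauss's lemma. Passing to a factor of an element of the kernel, we get an irreducible $\Phi\in L[U,V]$ with $\Phi(x^t,y^t)=0$. It has height at most $H$ and bidegree at most $(B_1,B_2)$.

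**$\Phi$ and $\delta\Phi$ are coprime.** Otherwise $\delta\Phi=c\Phi$ with $c\in L$, and every term of $\Phi$ satisfies the same equation. There are at least two terms. After substitution, the ratio of two of them is $\varphi\,x^{at}y^{bt}$, where $(a,b)\neq(0,0)$ and $\deg\varphi\le H$.

This ratio is killed by $\delta$, so it is a $p$-th power. Its degree is at most
$$H+t(nB_1+mB_2)<t+4mnt^2/A<p,$$
so it is constant. Then $t\deg(x^ay^b)=\deg\varphi<t$. Hence $x^ay^b$ is constant, a contradiction.

**A nonvanishing derivative.** By Bézout's theorem on $\mathbb P^1\times\mathbb P^1$, the local intersection numbers of $\Phi$ and $\delta\Phi$ sum to at most $2B_1B_2$. So at some $q\in\{q_1,\dots,q_i\}$ the local intersection number $\mu$ satisfies
$$\mu\le\frac{8mnt^2}{iA_0^2}=\frac{A_0}{4mn}<p .$$

We claim that $(\delta^j\Phi)(q)\ne0$ for some $j\le\mu+1$. If not, the ring homomorphism
$$L[U,V]\to L[z]/(z^{\mu+1}),\qquad\Psi\mapsto\sum_{j\le\mu}(\delta^j\Psi)(q)\,\frac{z^j}{j!},$$
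kills both $\Phi$ and $\delta\Phi$. It is surjective, because it maps onto the residue field and sends $U-U(q)$ to a generator of the maximal ideal. The local intersection number would then be at least $\mu+1$. This proves the claim.

**Counting places.** Take the least such $j$, and put $\psi=(\delta^j\Phi)(q)\,dx^{j}$. By the minimality of $j$ and the Leibniz rule, replacing $\Phi$ by $a\Phi$ and $\delta$ by $b\delta$, with $a,b\in L^*$, multiplies $(\delta^j\Phi)(q)$ by $ab^j$.

At a place $v$ with uniformizer $z$, we may therefore scale $\Phi$ to have $v(\Phi)=0$. We may also use $d/dz$ if $v\notin S$, and $z\,d/dz$ if $v\in S$. These derivations preserve $\mathcal O_v[U,V]$. For the original $\Phi$ this gives
$$v(\psi)\ge v(\Phi)\quad(v\notin S),\qquad v(\psi)\ge v(\Phi)-j\quad(v\in S).$$
If $(x^t,y^t)=q$ at $v$, the first bound improves by 1, because every derivative of $\Phi$ vanishes at $(x^t,y^t)$.

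Summing over all places gives $j(2\mathfrak g-2)\ge-H-j|S|+r(q)$. Therefore
$$r(q_i)\le r(q)\le H+2mn(\mu+1)\le\tfrac32A_0+3mn+5mnt^2/p .$$
Finally, sum over $i\le h$, using $\sum_{i\le h}i^{-1/3}\le\frac32h^{2/3}$ and $\frac94\cdot32^{1/3}<7.2$. ∎
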